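# Global regularity for large spherically symmetric solutions of the Dirac–Klein–Gordon and Maxwell–Dirac equations in three space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth spherically symmetric data of any size give global smooth solutions of the Dirac–Klein–Gordon and Dirac–Coulomb systems on $\mathbb R^{1+3}$, for all masses and either sign of the coupling. The second case includes the spherically symmetric (singlet) Maxwell–Dirac system. For the massless systems with compactly supported data, all of the charge escapes to null infinity. The proof combines a null-form estimate based on local conservation of charge with a Liouville theorem for solutions that radiate no charge.

## 1. Introduction

Let $\beta=\begin{pmatrix}I&0\\0&-I\end{pmatrix}$ and $\alpha_j=\begin{pmatrix}0&\sigma_j\\\sigma_j&0\end{pmatrix}$, where the $\sigma_j$ are the Pauli matrices. For $\psi:\mathbb R^{1+3}\to\mathbb C^4$ and real $\phi$, consider
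$$
\begin{gathered}
\partial_t\psi+\alpha\cdot\nabla\psi=-i(m+\phi)\beta\psi-iV\psi,\\
(\partial_t^2-\Delta+M^2)\phi=-g\,\psi^*\beta\psi,\qquad V=\frac{\kappa}{4\pi|x|}*|\psi|^2,
\end{gathered}\tag{1}
$$
with real constants $m,M,g,\kappa$. We treat two cases:

- **(DKG)** Dirac–Klein–Gordon: $\kappa=0$.
- **(DC)** Dirac–Coulomb: $\kappa\ne0$, $g=0$ and $\phi\equiv0$.

The conserved charge $\int|\psi|^2dx$ is invariant under the scaling of the massless equations. The energy has no sign.

We call $(\psi,\phi)$ *spherically symmetric* if $\phi$ is radial and $\psi$ has the standard partial wave form
$$
\psi=\begin{pmatrix}f_1(t,r)\,\chi\\ f_2(t,r)\,(\sigma\cdot x/r)\,\chi\end{pmatrix},\qquad r=|x|.\tag{2}
$$
Here $\chi\in\mathbb C^2$ is a fixed unit vector, and $f_1,f_2$ are complex valued. Write $H^\infty=\bigcap_kH^k(\mathbb R^3)$.

**Theorem 1.** *In both cases, all spherically symmetric data $(\psi,\phi,\partial_t\phi)|_{t=0}\in H^\infty$ give a unique global solution of (1) with $(\psi,\phi,\partial_t\phi)\in C(\mathbb R;H^\infty)$.*

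**Theorem 2.** *If, in addition, $m=M=0$ and the data have compact support, then*
$$\lim_{R\to\infty}\ \sup_{t\in\mathbb R}\int_{|x|\le|t|-R}|\psi(t,x)|^2dx=0 .$$

**Maxwell–Dirac.** A single spinor (2) generally carries a magnetic moment. The spherically symmetric Maxwell–Dirac system is therefore formulated for a singlet [13]. This is a pair of spinors (2) with the same $f_1,f_2$ and orthonormal $\chi_1,\chi_2$. Its total current $4\operatorname{Re}(f_1\bar f_2)\,x/r$ is radial, so Maxwell's equations are solved by $E=-\nabla V$, $B=0$. The system is then exactly (DC) with $\kappa>0$. Thus both theorems hold for the singlet Maxwell–Dirac system with arbitrary charge.

### Previous results

For three-dimensional (DKG), almost optimal local well-posedness is due to D'Ancona, Foschi and Selberg [11]. Small data global results include those of Bejenaru–Herr [2], Wang [22] and Borges [3]. For large data, the known results are of three kinds:

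- global existence under an exact or approximate Majorana condition, which makes the source $\psi^*\beta\psi$ zero or small (Chadam–Glassey [7], Bachelot [1], Candy–Herr [5]);
- global existence for a large scalar field and a small spinor (Cai–Dong–Li–Zhao [4]);
- results conditional on a priori bounds for the solution (Candy–Herr [6]).

The recent account in [3, §1.1] describes large data regularity as open outside such special classes.

For three-dimensional Maxwell–Dirac, the global theory concerns small data; see Flato–Simon–Taflin [14] and Herr–Ifrim–Spitz [17]. Cho–Hong–Lee [8] have a conditional large data theorem for Dirac–Hartree equations. In two dimensions, where the charge is subcritical, large data global existence is known [10, 16].

To my knowledge, Theorem 1 is the first global result for these systems in three dimensions with no restriction on the size of the data or of the interaction. In contrast, the charge-critical boson star equation, in which $\sqrt{m^2-\Delta}$ replaces the Dirac operator in attractive (DC), has radial solutions that blow up [15]. We do not address data without symmetry.

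### Method

Selberg [20], building on Huh [18], treated charge-critical Dirac equations in one dimension by using the flux of charge through null lines as a space-time norm. This norm is bounded a priori, and it controls null forms by Cauchy–Schwarz. We use this idea at every dyadic distance from the axis $r=0$. It gives the scale-invariant bound $|\phi|\le C/r$ for arbitrary data.

We then show that a singularity would produce a nonzero entire solution that radiates no charge, and that no such solution exists. This scheme is modelled on equivariant wave maps [9, 21] and on the rigidity of non-radiative waves of Duyckaerts–Kenig–Merle [12].

## 2. The radial equations

For $k\ge2$, (1) is a semilinear evolution equation with locally Lipschitz nonlinearity in $H^k\times H^{k+1}\times H^k$. The free flow and the nonlinearity preserve spherical symmetry.

*The solution continues in $H^\infty$ as long as $\|\psi\|_{L^\infty}$ stays bounded.* Indeed, $V$ is then bounded by conservation of charge, and $\phi$ is bounded by Kirchhoff's formula and Gronwall's lemma. The Moser product estimates, with $\|\nabla^kV\|_2\lesssim\||\psi|^2\|_{H^{k-2}}$, give linear differential inequalities for all Sobolev norms.

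The symmetry $(t,f_1,f_2)\mapsto(-t,\bar f_1,-\bar f_2)$ allows us to consider only forward evolution.

Set
$$u=r(f_1+f_2),\quad v=r(f_1-f_2),\quad W=r(m+\phi),\quad A=rV,\quad \mu=\frac{1-iW}{r},$$
$$\partial_\pm=\partial_t\pm\partial_r,\qquad D_\pm=\partial_\pm+iA/r,$$
$$\rho=\tfrac12(|u|^2+|v|^2),\qquad J=\tfrac12(|u|^2-|v|^2),\qquad S=\operatorname{Re}(u\bar v).$$
The functions $u/r,v/r,W/r,A/r$ are smooth up to $r=0$. Also $\rho=r^2|\psi|^2$ and $S=r^2\psi^*\beta\psi$. The Dirac equation reads
$$\partial_tf_1+\partial_rf_2+\tfrac2rf_2=-i(V+m+\phi)f_1,\qquad \partial_tf_2+\partial_rf_1=-i(V-m-\phi)f_2.$$
Hence (1) becomes
$$D_+u=\mu v,\qquad D_-v=-\bar\mu u,\tag{3}$$
$$\partial_+\partial_-W=-gS/r-M^2r\phi.\tag{4}$$
Since $A$ is real, $|f|$ changes along a null segment by at most the integral of the corresponding $|D_\pm f|$. We use this without comment.

From (3), $\rho_t+J_r=0$. The enclosed charge $q(t,r)=\int_0^r\rho(t,s)\,ds$ therefore satisfies
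$$\partial_+q=|v|^2,\qquad \partial_-q=-|u|^2,\qquad 0\le q\le Q,\tag{5}$$
where $Q=\|\psi\|_2^2/4\pi$. This gives the **flux bounds**: $\int|v|^2dr\le Q$ on every outgoing ray $t-r=\text{const}$, and $\int|u|^2dr\le Q$ on every incoming ray $t+r=\text{const}$.

Newton's formula $A=\kappa\int_0^\infty\min(1,r/s)\rho\,ds$ gives $|A|\le|\kappa|Q$ and
$$\kappa A\ge0,\qquad A_r=\kappa\int_r^\infty\frac{\rho}{s}\,ds,\qquad A_t=-\kappa r\int_r^\infty\frac{J}{s^2}\,ds.\tag{6}$$

Regularity will be measured by $Z=D_+v+v/r$, which satisfies
$$D_+(rv)=rZ,\qquad D_-Z=-i\,\frac{\partial_+W}{r}\,u+\frac{2i\kappa q-W^2}{r^2}\,v.\tag{7}$$
To verify the second identity, write
$$D_-Z=-(\partial_+\bar\mu)u-|\mu|^2v+[D_-,D_+]v-\bar\mu u/r+v/r^2 .$$
Then use $\partial_+\bar\mu=(i\partial_+W-\bar\mu)/r$ and $[D_-,D_+]=-2iV_r=2i\kappa q/r^2$.

For a point $(t,r)$, we write
$$\int_{\rm in}f=\int_{s\ge0}f(t-s,r+s)\,ds,\qquad \int_{\rm out}f=\int_{s\ge0}f(t+s,r+s)\,ds.$$
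The first integral stops at the initial time, if there is one. An $r$ inside such an integrand denotes the running radius.

## 3. Two lemmas

The first lemma is a weighted version of Selberg's null-form estimate.

**Lemma 3.** *For a smooth solution on a time interval $I$, and any $\tau\in I$,*
$$\iint_{t\in I,\ r>|t-\tau|}\frac{|u||v|}{r}\,dr\,dt\le CQ,$$
*where $C$ is an absolute constant.*

*Proof.* Put $\xi=r-(t-\tau)$ and $\eta=r+(t-\tau)$. By (5), $q_\xi=|u|^2/2$ and $q_\eta=|v|^2/2$. So the value of $q$ at $(\xi,\eta)$ lies between $q(\tau,\min(\xi,\eta))$ and $q(\tau,\max(\xi,\eta))$.

Let $R_{jk}$ be the part of $\{2^j\le\xi\le2^{j+1},\ 2^k\le\eta\le2^{k+1}\}$ with $t\in I$. The oscillation of $q$ on $R_{jk}$ is at most
$$Q_{jk}=q(\tau,2^{\max(j,k)+1})-q(\tau,2^{\min(j,k)}).$$
Integrating along null segments gives $\iint_{R_{jk}}|u|^2\lesssim2^kQ_{jk}$ and $\iint_{R_{jk}}|v|^2\lesssim2^jQ_{jk}$. Since $r\sim2^{\max(j,k)}$ on $R_{jk}$, this set contributes at most $C2^{-|j-k|/2}Q_{jk}$. Finally, $\sum_{j-k=d}Q_{jk}\le(|d|+1)Q$, and we sum over $d$. ∎

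The second lemma will exclude charge from self-similar regions. For functions on $\{0\le b<a\}$, define
$$\mathcal Ky(a,b)=\int_a^\infty\!\!\int_0^b\frac{y(a',b')}{(a'-b)(a'-b')}\,db'\,da'.$$

**Lemma 4.** *Let $y$ be Borel, with $0\le y\le C(a-b)^{-1/2}$ and $y\le C\mathcal Ky$. Then $y=0$.*

*Proof.* Fix $\theta_0<1$. For $\theta\le\theta_0$, let $Y(\theta)=\sup_{b\le\theta a}a^{1/2}y(a,b)$. This function is bounded and nondecreasing. If $b\le\theta a$ and $a'\ge a$, then
$$\int_0^by(a',b')\,db'\le (a')^{1/2}\int_0^\theta Y.$$
The denominator in $\mathcal K$ is at least $(1-\theta_0)^2(a')^2$. Hence $Y(\theta)\le C_{\theta_0}\int_0^\theta Y$, and Gronwall's lemma gives $Y=0$. ∎

## 4. A Liouville theorem

Let $\mathbb H=\mathbb R\times(0,\infty)$. A **trapped solution** with constant $K$ is a continuous quadruple $(u,v,W,A)$ on $\mathbb H$ with the following properties.

- $W$ and $A$ are real and $C^1$, with $A=0$ in case (DKG) and $W=0$ in case (DC).
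- The equations (3) hold along null lines, and (6) holds.
- One has
$$r^{1/2}(|u|+|v|)+|W|+|A|\le K,\qquad \sup_t\int_0^\infty\rho\,dr\le K.\tag{8}$$
- For some continuous function $\nu$,
$$\partial_+W=-g\int_{\rm in}\frac Sr,\qquad \partial_-W=\nu(t-r)+g\int_{\rm out}\frac Sr.\tag{9}$$

The decay in (8) says that no charge enters or leaves through null infinity. The function $\nu$ is the outgoing scalar radiation; it vanishes in case (DC).

A trapped solution is **regular** if also $|u|+|v|\le Kr$ and
$$\nu(\tau)=g\int_0^\infty\big[S(\tau-s,s)-S(\tau+s,s)\big]\frac{ds}s.\tag{10}$$
Equation (10) says that $\partial_+W+\partial_-W=0$ on the axis.

The class of trapped solutions with constant $K$ is invariant under
$$(u,v,W,A)\mapsto(\lambda^{1/2}u,\lambda^{1/2}v,W,A)(t_1+\lambda t,\lambda r).\tag{11}$$

**Proposition 5.** *A trapped solution with $\nu=0$ has $u=v=0$.*

*Proof.* **Step 1: smoothness and compactness.** Let $\Sigma^p_k$ consist of the $C^k$ functions on $\mathbb H$ with $|\partial^\gamma f|\le Cr^{-p-|\gamma|}$ for $|\gamma|\le k$. We claim that $u,v\in\Sigma_k^{1/2}$ for every $k$, with constants depending only on $k,K,g,\kappa$. The case $k=0$ is (8).

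Assume the claim for $k$. By (6) and (9), $W,A\in\Sigma^0_{k+1}$. By (3), $\partial_+u,\partial_-v\in\Sigma_k^{3/2}$, and hence $\partial_-(\mu v)\in\Sigma_k^{5/2}$. Since $u\to0$ as $r\to\infty$,
$$u(t,r)=-\int_0^\infty e^{i\Theta}(\mu v)(t+s,r+s)\,ds,\qquad \Theta=\int_0^s\frac{A(t+s',r+s')}{r+s'}\,ds'.$$
For $|\gamma|\le k+1$ we have $|\partial^\gamma_{t,r}e^{i\Theta}|\le Cr^{-|\gamma|}$, uniformly in $s$. Differentiating under the integral gives $\partial_-u\in\Sigma_k^{3/2}$. The same argument on incoming rays gives $\partial_+v\in\Sigma_k^{3/2}$. This proves the claim.

Consequently the trapped solutions with constant $K$ and $\nu=0$ form a compact set in $C^\infty_{\rm loc}(\mathbb H)$. The defining conditions pass to limits by dominated convergence and Fatou's lemma.

**Step 2: a nonzero solution that is small for $r\ge2$ at all times.** Suppose $(u,v)\ne0$. For every sufficiently small $\delta>0$, the set
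$$\Omega=\{r^{1/2}(|u|+|v|)\ge\delta\}$$
is nonempty. Translate time so that it meets $t=0$.

We claim that $r$ is bounded on $\Omega_n=\Omega\cap\{|t|\le nr\}$ for each $n$. Otherwise take points of $\Omega_n$ with radii $r_j\to\infty$, and apply (11) with $t_1=0$, $\lambda=r_j$. Step 1 gives a nonzero limit. Local conservation of charge gives
$$\int_{R+|t|}^\infty\rho(t,r)\,dr\le\int_R^\infty\rho(0,r)\,dr\longrightarrow0\qquad(R\to\infty).$$
So the limiting spinor vanishes for $r\ge|t|$.

In the backward cone use $a=r-t$, $b=-t-r$. By (3) and (8), the limit satisfies
$$|u(a,b)|\le C\int_0^b\frac{|v(a,b')|}{a-b'}\,db',\qquad |v(a,b)|\le C\int_a^\infty\frac{|u(a',b)|}{a'-b}\,da'.$$
Lemma 4 gives $v=0$, and then $u=0$. The forward cone is treated in the same way, with $a=t+r$, $b=t-r$ and $u,v$ interchanged. The limit is therefore zero, a contradiction.

Now choose $(t_n,r_n)\in\Omega_n$ with maximal $r_n$. If $|t-t_n|\le nr_n$ and $r\ge2r_n$, then $|t|\le nr$, so $(t,r)\notin\Omega$. Apply (11) with $t_1=t_n$, $\lambda=r_n$, and pass to a limit. We obtain a trapped solution with the same $K$, with $\nu=0$, and with
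$$(|u|+|v|)(0,1)\ge\delta,\qquad r^{1/2}(|u|+|v|)\le\delta\quad\text{for } r\ge2,\ t\in\mathbb R.$$

**Step 3: for small $\delta$, this solution is static.** Put
$$U_j(r)=\sup_t\max(|\partial_t^ju|,|\partial_t^jv|),\qquad B_j(r)=\sup_t(|\partial_t^jW|+|\partial_t^jA|).$$
By (9),
$$2W_t=g\int_r^\infty\big[S(t+s-r,s)-S(t-s+r,s)\big]\frac{ds}s.$$
For $j\ge1$, the mean value theorem gives $|\partial_t^jW|\le|g|\int_r^\infty\sup_t|\partial_t^jS|\,ds$. Similarly, (6) and $J=\int_r^\infty\rho_t\,ds$ give $|\partial_t^jA|\le|\kappa|\int_r^\infty\sup_t|\partial_t^j\rho|\,ds$. Thus
$$B_j(r)\le C_j\sum_{i=0}^j\int_r^\infty U_iU_{j-i}\,ds\qquad(j\ge1).\tag{12}$$
Differentiating (3) $k$ times in $t$ and integrating from infinity gives
$$U_k(r)\le\int_r^\infty\Big[(1+K)U_k+\sum_{j=1}^k\binom kjB_jU_{k-j}\Big]\frac{ds}s.\tag{13}$$

The numbers $X_j=\sup_{r\ge2}r^{j+1/2}U_j(r)$ are finite by Step 1, and $X_0\le\delta$. From (12) and (13),
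$$X_k\le\frac{1+K}{k+1/2}\,X_k+C_k\sum_{i+j+l=k}X_iX_jX_l.$$
Fix an integer $k\ge2(1+K)$. The Landau–Kolmogorov inequality on $\mathbb R$ states that
$$\|f^{(j)}\|_\infty\le C_k\|f\|_\infty^{1-j/k}\|f^{(k)}\|_\infty^{j/k}\qquad(0\le j\le k).$$
Applied in $t$, it gives $X_j\le C_kX_0^{1-j/k}X_k^{j/k}$. Therefore
$$X_k\le\big(\tfrac12+C_k\delta^2\big)X_k.$$
The constants do not depend on $\delta$. For small $\delta$ we conclude that $X_k=0$, and hence $X_1=0$.

Now fix $r_0\in(0,2)$. Taking $j=k=1$ in (12) and (13) gives $U_1(r)\le C_{r_0}\int_r^2U_1$ on $[r_0,2]$. So $U_1=B_1=0$ for all $r>0$.

**Step 4: static solutions vanish.** In case (DKG), $u'=\mu v$ and $v'=\bar\mu u$, so $S'=2\rho/r$. Since $|S|\le\rho$, we get $(rS)'\ge\rho$. As $S\in L^1(0,\infty)$, the function $rS$ tends to zero along some sequence $r\to0$ and along some sequence $r\to\infty$. Hence $\rho=0$, a contradiction.

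In case (DC), the functions $G=(u+v)/2$ and $F=i(u-v)/2$ solve
$$rG'=G-AF,\qquad rF'=-F+AG.$$
A nonzero solution of this linear system vanishes nowhere, so $\rho>0$. If $\kappa<0$, replace $(A,F)$ by $(-A,-F)$. Then (6) gives $A\ge0$ and $A'>0$. Taking real or imaginary parts, we obtain a nonzero real solution $(G,F)$ in $L^2(0,\infty)$ that tends to zero at infinity.

The function $H=A(G^2+F^2)-2FG$ satisfies $H'=A'(G^2+F^2)>0$ and $H(\infty)=0$. Thus $H<0$, and $z=G/F$ is well defined and positive. Moreover,
$$rz'=-H/F^2>0,\qquad r(\log F^2)'=2(Az-1).$$
Since $Az$ is nondecreasing, $s\mapsto\log\big(e^sF(e^s)^2\big)$ is convex on $\mathbb R$. The exponential of a finite convex function is not integrable on $\mathbb R$. This contradicts $F\in L^2$. ∎

**Proposition 6.** *A regular trapped solution has $u=v=0$.*

*Proof.* Only case (DKG) remains. We use the energy on outgoing cones to remove the scalar radiation.

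By (9) and (10), $|\partial_+W|\le C\min(1,r^{-1})$ and $|\partial_-W|\le C$. With (3), this gives
$$|\partial_-(\mu v)|\le Cr^{-3/2},\qquad |\partial_+(\bar\mu u)|\le C\min(r^{-3/2},r^{-5/2}).$$
Differentiate $u=-\int_{\rm out}\mu v$ and $v=-\int_{\rm in}\bar\mu u$. We find that $u,v\in C^1(\mathbb H)$, that their mixed null derivatives are continuous, and that
$$|\partial_-u|\le Cr^{-1/2},\qquad |\partial_+v|\le C\min(r^{-1/2},r^{-3/2}).$$

Let $P=\operatorname{Im}(\mu\bar uv)$. From (3),
$$\partial_-\operatorname{Im}(\bar v\,\partial_+v)+\partial_+P=2\operatorname{Im}\big((\partial_+\mu)\bar uv\big),$$
$$\partial_+\operatorname{Im}(\bar u\,\partial_-u)+\partial_-P=2\operatorname{Im}\big((\partial_-\mu)\bar uv\big).$$
The right sides add up to $-4W_tS/r$. From (9), $\partial_-(\partial_+W)^2+\partial_+(\partial_-W)^2=-4gW_tS/r$. Hence $\partial_-\mathcal E_++\partial_+\mathcal E_-=0$, where
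$$\mathcal E_+=(\partial_+W)^2-g\operatorname{Im}(\bar v\,\partial_+v)-gP,\qquad \mathcal E_-=(\partial_-W)^2-g\operatorname{Im}(\bar u\,\partial_-u)-gP.$$

The bounds above show three things:

- $|\mathcal E_+|\le C(1+r)^{-2}$;
- $\mathcal E_+-\mathcal E_-\to0$ as $r\to0$, locally uniformly in $t$, by (10);
- $\mathcal E_--\nu(t-r)^2\to0$ uniformly as $r\to\infty$.

Integrate the conservation law over $\{\tau_1\le t-r\le\tau_2,\ r\ge r_0,\ t+r\le R\}$, and let $r_0\to0$ and $R\to\infty$. This gives
$$E(\tau_1)-E(\tau_2)=\int_{\tau_1}^{\tau_2}\nu^2,\qquad E(\tau):=2\int_0^\infty\mathcal E_+(\tau+s,s)\,ds.$$
Since $E$ is bounded, $\nu\in L^2(\mathbb R)$.

The time translates of the solution are uniformly locally Lipschitz on $\mathbb H$, and hence precompact. By dominated convergence, every limit is a regular trapped solution, and the corresponding translates of $\nu$ converge pointwise. Because $\nu\in L^2$, a limit along $|\tau|\to\infty$ has zero scalar radiation. By Proposition 5, its spinor vanishes.

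Thus $(u,v)(\tau+\cdot,\cdot)\to0$ locally uniformly as $|\tau|\to\infty$. By (9) and dominated convergence, $E(\tau)\to0$ at both ends. Hence $\nu=0$, and Proposition 5 applies to the original solution. ∎

## 5. Estimates near a possible singularity

Suppose a solution as in Theorem 1 has a finite maximal time. Translate time so that it is defined on $[-T,0)$. Constants may now depend on the data and on $T$.

### 5.1. Scale-invariant bounds

By the radial Sobolev inequality, $u,v,r\phi,r\phi_t$ are bounded at $t=-T$. Apply d'Alembert's formula to (4) for $w=r\phi$, which vanishes at $r=0$. At a point $(t,r)$, the source is integrated over a subset of $\{(t',r'):r'\ge|t'-\tau|\}$, where $\tau=\max(t-r,-T)$. Lemma 3 gives
$$\|w(t)\|_\infty\le C+C|g|Q+M^2T\int_{-T}^t\|w(t')\|_\infty\,dt'.$$
So $w$ is bounded, and $|\mu|\le C(1+1/r)$. By the flux bound and Cauchy–Schwarz,
$$|v|\le C+\int_{\rm in}|\mu||u|\le C(1+r^{-1/2}).\tag{14}$$

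We now work in $\mathcal D=\{-T\le t<0,\ t+r\le1\}$. This region is bounded, and it contains the past null segments from each of its points. Integrating (4) along incoming rays, with (14) and the flux bound, we obtain on $\mathcal D$
$$|W|+|A|+q\le C,\qquad |v|\le Cr^{-1/2},\qquad|\partial_+W|\le Cr^{-1}.\tag{15}$$

Let
$$\mathcal F=|\partial_+W|\frac{|u|}r+(W^2+2|\kappa|q)\frac{|v|}{r^2}.$$
Equations (4) and (7) give the following, with $\varepsilon=1$:
$$\Big|\partial_+\partial_-W+g\frac Sr\Big|+\Big|\partial_+W+g\int_{\rm in}\frac Sr\Big|\le C\varepsilon,\qquad |Z|\le C\varepsilon+\int_{\rm in}\mathcal F.\tag{16}$$
By (15) and the flux bound, the parts of these integrals with radius at least $R$ satisfy
$$\int_{{\rm in},\,r\ge R}\frac{|S|}r\le\frac CR,\qquad \int_{{\rm in},\,r\ge R}\mathcal F\le\frac C{R^{3/2}}.\tag{17}$$

The rescaling (11) multiplies $Z$ by $\lambda^{3/2}$. It preserves (3), (5)–(7), (15) and (17). If $\lambda\le1$, the rescaled solution satisfies (16) with $\varepsilon=\lambda$. Estimates for a rescaled solution always refer to the rescaled region $\mathcal D$.

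### 5.2. The regularity scale

Define
$$N(t)=\max_{r:\,(t,r)\in\mathcal D}|Z(t,r)|,\qquad\lambda(t)=N(t)^{-2/3}\in(0,\infty].$$
The function $N$ is continuous on $[-T,0)$.

Suppose $|Z|\le N_0$ on the outgoing segment from the axis to $(t,r)$. Then (7), (3) and (5) give, in turn,
$$|v|\le N_0r/2,\qquad |u|\le CN_0r,\qquad q\le N_0^2r^3.\tag{18}$$

**Lemma 7.** *$N$ is unbounded.*

*Proof.* Suppose it is bounded. Integrating $D_+(rv)=rZ$ from the axis or from the initial time gives $|v|\le Cr$ on $\mathcal D$. Outside $\mathcal D$ we have $r>1$, so $|v|\le C$ by (14). Hence $|v|\le Cr$ and $|\mu v|\le C$ everywhere. Integrating $D_+u=\mu v$ gives $|u|\le Cr$. Thus $\psi$ is bounded and the solution continues, a contradiction. ∎

**Lemma 8.** *Let a rescaled solution be defined for $-\ell\le t\le\ell'$, where $\ell'\ge0$. Assume that $\varepsilon\le1$, that $|Z|\le3$ for these times, and that $\max_r|Z(0,r)|=1$.*

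*(a) At points with $t-r\ge2-\ell$ and $t\le\ell'$,*
$$|u|+|v|+|W|\le Cr,\qquad q\le Cr^3,\qquad|\partial_+W|\le C.$$

*(b) There are $R,c>0$, independent of the rescaling, with the following property. If $\varepsilon\le c$ and $\ell\ge2R+2$, then $q\ge c$ at some point of $[-R,0]\times[0,R]$.*

*Proof.* (a) By (18), the bounds for $u,v,q$ hold whenever $t-r\ge-\ell$. If $t-r\ge2-\ell$, they hold on the part of the past incoming ray with radius at most $1$. Then (16) and (17) bound $\partial_+W$. Integrating from the axis bounds $W$.

(b) Choose $r_1$ with $|Z(0,r_1)|=1$. For large $R$ and small $\varepsilon$, (16) and (17) show that $r_1<R$ and
$$\int_\Gamma\mathcal F\ge\tfrac12,\qquad\Gamma=\{(r_1-s,s):r_1\le s\le R\}.$$
By (a) and (15), $\mathcal F\le C(|u|/r+|v|)$ on $\Gamma$.

Let $\bar q=\max_\Gamma q$. On the outgoing segments from the axis to $\Gamma$ we have $q\le\bar q$ and $|D_+v|\le C$. Integrating the derivative of $|v|^3$ along them and using (5) gives $|v|^3\le C\bar q$. Together with $|v|\le Cr$, this yields $|v|\le C\bar q^{1/6}r^{1/2}$. By (3), $u$ satisfies the same bound. Therefore $\frac12\le C_R\,\bar q^{1/6}$. ∎

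**Proposition 9.** *There is no sequence of rescaled solutions, on regions exhausting $\mathbb H$, such that:*

1. *$\varepsilon_n\to0$;*
2. *$|Z_n|\le3$ for $|t|\le n$, and $\max_r|Z_n(0,r)|=1$;*
3. *on each compact subset of $\mathbb H$, for large $n$, $|u_n|\le p_n(t-r)+Cr^{-1/2}$, where $C$ is fixed and $p_n\to0$ in $L^2_{\rm loc}(\mathbb R)$.*

*Proof.* Suppose there is such a sequence. For large $n$, Lemma 8(a) applies on any given bounded set. There we have the following uniform bounds.

- Both null derivatives of $v_n$ are bounded, by (3) and the bound on $Z_n$.
- Both null derivatives of $W_n$ are bounded. For $\partial_-W_n$, use (16) and $\partial_-W_n=-\partial_+W_n$ on the axis.
- $|\partial A_n|\le C/r$, by (6).

Along a subsequence, $v_n,W_n,A_n$ converge locally uniformly in $\mathbb H$. So does $u_n$, since it is obtained by integrating $D_+u_n=\mu_nv_n$ from the axis, and $|\mu_nv_n|\le C$.

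The limit satisfies (3), (15) and $|u|+|v|\le Cr$, and its charge is at most $Q$. Hypothesis 3 gives $|u|\le Cr^{-1/2}$, so (8) holds. The identities (6) pass to the limit, because the charge bound makes their tails uniformly small.

By (16), (17) and $|S_n|\le Cr^2$, we have $\partial_+W_n\to-g\int_{\rm in}S/r$ locally uniformly up to the axis. Also
$$\partial_-W_n(t,r)=-\partial_+W_n(t-r,0)-g\int_0^rS_n(t-r+s,s)\frac{ds}s+O(\varepsilon_nr).$$
Passing to the limit gives (9) and (10).

The limit is thus a regular trapped solution. It is nonzero by Lemma 8(b), since $q_n\le Cr^3$ prevents loss of charge at the axis. This contradicts Proposition 6. ∎

## 6. Proof of Theorem 1

We continue in the setting of Section 5 and construct a sequence forbidden by Proposition 9.

**Charge concentrates.** By (5), $q(t,|t|)$ decreases to a limit $Q_*$ as $t\uparrow0$. By Lemma 7, there are times $t_j\uparrow0$ with $N(t_j)=\max_{[-T,t_j]}N\to\infty$. Rescale about $t_j$ by $\lambda(t_j)$, and apply Lemma 8(b) with $\ell'=0$.

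In the original variables, this gives points $(t_j',r_j')\to(0,0)$ at which $q\ge c$. For fixed $t<0$ and large $j$, (5) gives $q(t,t_j'+r_j'-t)\ge c$. Letting $j\to\infty$ shows that $Q_*\ge c>0$.

**No charge remains in the self-similar region.** In the cone $r\le-t$, use $a=r-t$ and $b=-t-r$. Let $p(a)=|u(a,0)|$, which lies in $L^2$ by the flux bound. Extend $p$ and $v$ by zero before the initial time. By (3),
$$|u(a,b)|\le p(a)+C\int_0^b\frac{|v(a,b')|}{a-b'}\,db'\le p(a)+C(a-b)^{-1/2}.\tag{19}$$
Inserting the first inequality into the equation for $v$ gives
$$|v(a,b)|\le C+C\int_a^\infty\frac{p(a')}{a'-b}\,da'+C\,\mathcal K|v|(a,b).$$

Take any sequence $\lambda_j\to0$, and set $y(a,b)=\limsup_j\lambda_j^{1/2}|v(\lambda_ja,\lambda_jb)|$. The dilates $\lambda_j^{1/2}p(\lambda_j\,\cdot)$ tend weakly to zero in $L^2$. The bound (15) supplies an integrable majorant for the last term. The reverse Fatou lemma therefore gives $y\le C\mathcal Ky$, and $y=0$ by Lemma 4.

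For $0<\theta<1$, dominated convergence now gives, in the coordinates $(a,b)$,
$$q(\lambda_j,0)-q(\lambda_j,\theta\lambda_j)=\frac12\int_0^\theta\lambda_j|v(\lambda_j,\lambda_jb)|^2\,db\longrightarrow0.$$
In the coordinates $(t,r)$, this says
$$\lim_{t\uparrow0}q(t,\delta|t|)=Q_*\qquad\text{for every }\delta\in(0,1).\tag{20}$$

**The regularity scale is smaller than self-similar.** Suppose $\lambda(t)\ge c_0|t|$ for all $t$ near $0$. Then (18) gives $q(t,\delta|t|)\le(\delta/c_0)^3$. For small $\delta$ this contradicts (20). Hence
$$\liminf_{t\uparrow0}\lambda(t)/|t|=0.$$

**Selection of times.** We use the standard doubling argument [19]. Choose $s_0\in(-T/2,0)$ with $\lambda(s_0)\le|s_0|/(4n)$. Given $s_j$, choose $s_{j+1}$, if possible, with
$$|s_{j+1}-s_j|\le n\lambda(s_j),\qquad\lambda(s_{j+1})<\lambda(s_j)/2.$$
All the intervals $|t-s_j|\le n\lambda(s_j)$ lie in $|t-s_0|\le|s_0|/2$, where $\lambda$ has a positive lower bound. So the process stops at some time $t_n$. With $\lambda_n=\lambda(t_n)$, we have
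$$\lambda(t)\ge\lambda_n/2\quad\text{for }|t-t_n|\le n\lambda_n,\qquad\lambda_n\to0.$$

Rescale about $t_n$ by $\lambda_n$. The rescaled backward cones exhaust $\mathbb H$. Hypothesis 1 of Proposition 9 holds with $\varepsilon_n=\lambda_n$, and hypothesis 2 holds because $2^{3/2}<3$. By (19), hypothesis 3 holds with
$$p_n(\tau)=\lambda_n^{1/2}p(|t_n|-\lambda_n\tau).$$
Indeed, $p_n\to0$ in $L^2_{\rm loc}$ because $p\in L^2$ and $\lambda_n\to0$. This contradicts Proposition 9, so the maximal time is infinite. ∎

## 7. Proof of Theorem 2

The solution is global by Theorem 1. Let the data be supported in $r<R_0$, and translate time so that they are given at $t=-R_0$.

The free part of $W=r\phi$ is bounded for all time. Since $M=0$, Lemma 3 bounds $W$ for all time. Replace $\mathcal D$ by $\{t\ge-R_0,\ t+r\ge0\}$. The incoming rays in this region start where $v$, $\partial_+W$ and $Z$ vanish. Hence (15)–(17) hold there with $\varepsilon=0$, and they survive every rescaling, large or small. The proofs of (18), Lemma 8 and Proposition 9 therefore apply to time intervals in $t>0$. The maximum defining $N(t)$ exists because $|Z|\le Cr^{-3/2}$.

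In the forward cone use $a=t+r$, $b=t-r$. By (5), $Q(b)=\lim_{a\to\infty}q(a,b)$ is nonincreasing in $b$. Call its limit $Q_\infty$. Since
$$\int_{|x|\le t-R}|\psi|^2dx\le4\pi Q(R),$$
it suffices to prove $Q_\infty=0$.

By (3) and (15), the limit $p(b)=\lim_{a\to\infty}|u(a,b)|$ exists. Moreover, $h=\big||u|-p(b)\big|$ satisfies
$$h(a,b)\le C\int_a^\infty\frac{|v(a',b)|}{a'-b}\,da'\le C(a-b)^{-1/2}.\tag{21}$$
By the flux bounds and Fatou's lemma, both $p$ and $v_0(a)=|v(a,0)|$ lie in $L^2(0,\infty)$. From (3),
$$|v(a,b)|\le v_0(a)+C\int_0^b\frac{p(b')+h(a,b')}{a-b'}\,db'.\tag{22}$$
Combining (21) and (22),
$$h(a,b)\le C\int_a^\infty\frac{v_0(a')}{a'-b}\,da'+\frac C{a-b}\int_0^bp+C\,\mathcal Kh(a,b).$$

Write $f^{(j)}=\lambda_j^{1/2}f(\lambda_j\,\cdot)$ for any sequence $\lambda_j\to\infty$. The functions $p^{(j)}$ and $v_0^{(j)}$ tend weakly to zero in $L^2$. As in Section 6, Lemma 4 gives $h^{(j)}\to0$ pointwise.

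Fix $\theta\in(0,1)$ and rescale (22), with $b=\theta$ and $a\ge1$. The first term tends to zero in $L^2(1,\infty)$. The second tends to zero pointwise and is bounded by $C_\theta/a$. Thus $\int_1^\infty|v^{(j)}(a,\theta)|^2da\to0$. By (5), in the coordinates $(t,r)$,
$$\lim_{t\to\infty}q(t,\delta t)=Q_\infty\qquad\text{for every }\delta\in(0,1).$$

Suppose $Q_\infty>0$. If $\lambda(t)\ge c_0t$ for all large $t$, then (18) gives $q(t,\delta t)\le\big(\delta/(c_0(1-\delta))\big)^3$. This is impossible for small $\delta$. So $\liminf_{t\to\infty}\lambda(t)/t=0$.

Run the doubling argument from a time $s_0\ge n$ with $\lambda(s_0)\le s_0/(4n)$. The resulting rescalings satisfy hypotheses 1 and 2 of Proposition 9. By (21), they satisfy hypothesis 3 with $p_n(\tau)=\lambda_n^{1/2}p(t_n+\lambda_n\tau)$, because
$$\int_{-n}^np_n^2\le\int_{n/2}^\infty p^2\longrightarrow0.$$
This contradiction proves $Q_\infty=0$. ∎
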